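# The Hénon–Devaney map is ergodic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hénon–Devaney map $(x,y)\mapsto(x+1/y,\;y-1/y-x)$ is conservative and ergodic for Lebesgue measure on the plane. This answers a question of Devaney from 1981. We also prove that the map is a K-automorphism, that its correlations are asymptotic to $1/(2\pi^2n\log n)$, and that its Birkhoff sums, divided by $\log\log N$, obey an exponential limit law. The same results hold for a family of birational maps with any finite number of poles. The main tool is an exact correlation formula, derived from invariant cones in Fourier space.

## 1. Introduction

Hénon introduced the map
$$H(x,y)=\Big(x+\frac1y,\;y-\frac1y-x\Big)$$
as an asymptotic form of the restricted three-body problem. It preserves Lebesgue measure $\mu$ on $\mathbb R^2$, and is regarded as the two-dimensional analogue of Boole's transformation $x\mapsto x-1/x$.

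**Previous results.** In dimension one, Adler and Weiss [AW] proved that Boole's transformation is ergodic. Aaronson [A1] developed the ergodic theory of inner functions of the half-plane, and [DM] contains recent mixing results for them.

For $H$, Devaney [D] constructed a topological conjugacy with the baker transformation. Hence $H$ is transitive and has dense periodic points. He asked whether $H$ is ergodic. Lenarduzzi [L] gave a new symbolic coding and recorded the question as open. Leal and Muñoz [LM1, LM2] studied the topological dynamics and the attractors of deformations of $H$. These results do not describe Lebesgue-typical orbits, and I know of no earlier proof even that almost every orbit is recurrent.

**New results.** Fix $r\ge1$, real numbers $b_1<\dots<b_r$, and $a_1,\dots,a_r>0$. Put
$$f(y)=\sum_{\nu=1}^r\frac{a_\nu}{b_\nu-y},\qquad M=\sum_{\nu=1}^r a_\nu,\qquad T(u,y)=\big(u+f(y),\;y+u+f(y)\big).$$
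For $f(y)=-1/y$, the substitution $u=-x$ turns $T$ into $H$, and $M=1$.

The map $T$ is a composition of two shears. It preserves $\mu$, and all its positive and negative iterates are defined off a null set. Write $T^n(u_0,y_0)=(u_n,y_n)$. Then $u_n=y_n-y_{n-1}$ and
$$y_{n+1}-2y_n+y_{n-1}=f(y_n).\tag{1}$$

**Theorem A.** *The map $T$ is conservative and ergodic with respect to $\mu$. In particular, almost every orbit is dense in the plane. Moreover, $T$ is a K-automorphism.*

Conservative means that there is no wandering set of positive measure. The K-property [P] means that there is a σ-algebra $\mathcal F\supset T^{-1}\mathcal F$, on which $\mu$ is σ-finite, such that modulo null sets $\bigvee_nT^n\mathcal F$ is the Borel σ-algebra and $\bigcap_nT^{-n}\mathcal F$ is trivial.

**Theorem B.** *If $g,h:\mathbb R^2\to\mathbb R$ are bounded, compactly supported and continuous almost everywhere, then*
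$$\lim_{n\to\infty}\;2\pi^2M\,n\log n\int g\cdot h\circ T^n\,d\mu=\int g\,d\mu\int h\,d\mu .$$

**Theorem C.** *Let $g\in L^1(\mu)$. Under any probability measure that is absolutely continuous with respect to $\mu$,*
$$\frac{2\pi^2M}{\log\log N}\sum_{n=1}^{N}g\circ T^n\;\longrightarrow\;\mathcal E\int g\,d\mu$$
*in distribution, where $\mathcal E$ is an exponential random variable of mean one.*

**Method.** The starting point is Shchetka's nonlinear Fourier escape argument for Blaschke diffeomorphisms of the two-torus [S]; see [SBJ] for earlier spectral work on such maps. In [S], the map extends holomorphically to the bidisc, and so does its inverse after one coordinate is reflected. Thus the map and its inverse preserve complementary cones of frequencies. Correlations are estimated by splitting the time interval and using one cone on each part.

The map $T$ has the same structure, with a product of half-planes in place of the bidisc. Here the spectrum of frequencies is continuous and there is no gap at zero. Instead of an escape estimate, we split at every intermediate time and obtain an exact formula (§2), whose asymptotics give Theorem B (§3). The divergence of $\sum 1/(n\log n)$, together with a distortion estimate (§4), then gives Theorems A and C (§§5–6).

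## 2. Fourier cones and an exact correlation formula

Let $\mathbb H$ be the upper half-plane. Put $x_{2n}=u_n$ and $x_{2n+1}=y_n$. Then
$$x_{k+1}=x_{k-1}+\varphi_k(x_k),\qquad \varphi_k=\begin{cases}f,&k\text{ odd},\\ \mathrm{id},&k\text{ even}.\end{cases}$$
Each $\varphi_k$ is a real rational function mapping $\mathbb H$ into $\mathbb H$. Off a null set, each pair $(x_k,x_{k+1})$ is a coordinate system in which $\mu=dx_k\,dx_{k+1}$.

We work in the real Hilbert space $L^2(\mu)$. Let $\mathcal H_k$ be the subspace of functions whose Fourier transform in the coordinates $(x_k,x_{k+1})$ is supported in the cone $\{(\xi,\eta):\xi\eta\ge0\}$. For $z\in\mathbb H$, the Poisson kernel is
$$P_z(x)=\frac{\operatorname{Im}z}{\pi|x-z|^2}=\frac1{2\pi i}\Big(\frac1{x-z}-\frac1{x-\bar z}\Big),\qquad x\in\mathbb R.$$
For $\alpha,\beta\in\mathbb H$, put $P^k_{\alpha,\beta}=P_\alpha(x_k)P_\beta(x_{k+1})$.

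**Lemma 1.** *For all $k$ and all $\alpha,\beta,\gamma\in\mathbb H$:*

1. $\mathcal H_k\subset\mathcal H_{k-1}$;
2. $P^{k-1}_{\alpha,\beta}-P^k_{\beta,\;\alpha+\varphi_k(\beta)}\perp\mathcal H_k$;
3. $P^k_{\beta,\gamma}-P^{k-1}_{\gamma-\overline{\varphi_k(\beta)},\;\beta}\in\mathcal H_{k-1}$.

*Proof.* Write $x=x_k$. For $F\in L^2(\mu)$ and $\xi>0$, define the partial Fourier transforms at fixed $x$:
$$F^\pm(\xi,x)=\int F\,e^{-i\xi x_{k\pm1}}\,dx_{k\pm1}.$$
Negative $\xi$ need not be considered, because $F$ is real. Let $H^2\subset L^2(\mathbb R)$ be the Hardy space of $\mathbb H$. By the Paley–Wiener theorem,
$$F\in\mathcal H_{k-1}\iff F^-(\xi,\cdot)\in H^2,\qquad F\in\mathcal H_k\iff F^+(\xi,\cdot)\in H^2,$$
and $F\perp\mathcal H_k$ if and only if $\overline{F^+(\xi,\cdot)}\in H^2$. Each condition is required for almost every $\xi>0$.

We have $F^-=\Theta F^+$, where $\Theta(x)=e^{i\xi\varphi_k(x)}$ is bounded and holomorphic on $\mathbb H$ and unimodular on $\mathbb R$. This proves the first statement.

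The function $P_\beta\cdot(\Theta-\Theta(\beta))$ belongs to $H^2$, since the pole at $\beta$ cancels. Also $\int P_\alpha(s)e^{-i\xi s}ds=e^{-i\xi\bar\alpha}$. For the difference $F$ in the second statement, this gives
$$\overline{F^+}=e^{i\xi\alpha}P_\beta\cdot(\Theta-\Theta(\beta))\in H^2.$$
For the difference $F$ in the third, it gives
$$F^-=e^{-i\xi\bar\gamma}P_\beta\cdot(\Theta-\Theta(\beta))\in H^2.\qquad\square$$

Fix $N\ge1$ and $z_0,z_1,w_N,w_{N+1}\in\mathbb H$. Define a forward orbit and a reflected backward orbit, both in $\mathbb H$, by
$$z_{k+1}=z_{k-1}+\varphi_k(z_k),\qquad w_{k-1}=w_{k+1}-\overline{\varphi_k(w_k)}.\tag{2}$$
Put $d_k=z_k-\bar w_k\in\mathbb H$. Write $\varphi[z,w]=\frac{\varphi(z)-\varphi(w)}{z-w}$, with $\varphi[z,z]=\varphi'(z)$.

**Proposition 2.** *We have*
$$2\pi^2\big\langle P^0_{z_0,z_1},P^N_{w_N,w_{N+1}}\big\rangle=\operatorname{Re}\Big[\frac1{d_0\bar d_1}-\frac1{d_Nd_{N+1}}-\sum_{k=1}^N\frac{\varphi_k[z_k,w_k]}{d_{k-1}d_{k+1}}\Big].\tag{3}$$

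*Proof.* Let $g_k=P^k_{z_k,z_{k+1}}$ and $h_k=P^k_{w_k,w_{k+1}}$. By Lemma 1, $g_{k-1}-g_k\perp\mathcal H_k$ and $h_N-h_k\in\mathcal H_k$ for $1\le k\le N$. Hence
$$\langle g_0,h_N\rangle=\langle g_N,h_N\rangle+\sum_{k=1}^N\langle g_{k-1}-g_k,h_k\rangle.\tag{4}$$
We use the convolution identity $\int P_zP_w\,dx=\frac1\pi\operatorname{Im}\frac{-1}{z-\bar w}$. It gives
$$2\pi^2\langle g_k,h_k\rangle=\operatorname{Re}\Big[\frac1{d_k\bar d_{k+1}}-\frac1{d_kd_{k+1}}\Big].\tag{5}$$
Integrating first in $x_{k-1}$, it also gives
$$\langle g_{k-1},h_k\rangle=\frac1\pi\operatorname{Im}\int R\,P_{z_k}P_{w_k}\,dx,\qquad R(x)=\frac{-1}{z_{k-1}-\bar w_{k+1}+\varphi_k(x)}.$$
The rational function $R$ is bounded on $\mathbb H$. By (2), $R(z_k)=-1/d_{k+1}$ and $R(w_k)=-1/d_{k-1}$. Also $R[z_k,w_k]=\varphi_k[z_k,w_k]/(d_{k-1}d_{k+1})$. The residue theorem, with a passage to the limit if $z_k=w_k$, yields
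$$\int R\,P_{z_k}P_{w_k}\,dx=\frac1{2\pi i}\Big(R[z_k,w_k]-\frac{R(z_k)}{d_k}+\frac{R(w_k)}{\bar d_k}\Big).$$
Therefore
$$2\pi^2\langle g_{k-1},h_k\rangle=\operatorname{Re}\Big[\frac1{d_{k-1}\bar d_k}-\frac1{d_kd_{k+1}}-\frac{\varphi_k[z_k,w_k]}{d_{k-1}d_{k+1}}\Big].\tag{6}$$
Substituting (5) and (6) into (4) and telescoping gives (3). $\square$

## 3. Proof of Theorem B

Put $\sigma_t=\sqrt{2M\log t}$ for $t>1$.

**Lemma 3.** *If $(U_0,Y_0)\in\mathbb H^2$ and $(U_n,Y_n)=T^n(U_0,Y_0)$, then $U_n\sim i\sigma_n$ and $Y_n\sim in\sigma_n$.*

*Proof.* The sequence $\operatorname{Im}U_n$ increases, so $\operatorname{Im}Y_n\ge n\operatorname{Im}U_0$. Hence $f(Y_n)=O(1/n)$, $U_n=O(\log n)$ and $Y_n=O(n\log n)$. In particular, the principal logarithm satisfies $\log Y_n\sim\log n$.

Since $f(Y)=-M/Y+O(|Y|^{-2})$ at infinity,
$$U_{n+1}^2-U_n^2=2U_{n+1}f(Y_n)-f(Y_n)^2=-2M\frac{U_{n+1}}{Y_n}+O\Big(\frac{\log n}{n^2}\Big).$$
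Also
$$\log Y_{n+1}-\log Y_n=\frac{U_{n+1}}{Y_n}+O\Big(\frac{\log^2n}{n^2}\Big).$$
So $U_n^2+2M\log Y_n$ converges, and $U_n^2\sim-\sigma_n^2$. As $U_n\in\mathbb H$, we get $U_n\sim i\sigma_n$. Finally, $Y_n=Y_0+\sum_{j=1}^nU_j\sim in\sigma_n$. $\square$

Take $N=2n$ in (3), keeping the four points $z_0,z_1,w_{2n},w_{2n+1}$ fixed as $n\to\infty$. Put
$$U_j=z_{2j},\qquad Y_j=z_{2j+1},\qquad U'_l=-\bar w_{2(n-l)},\qquad Y'_l=w_{2(n-l)-1}.$$
By (2), both $(U_j,Y_j)$ and $(U'_l,Y'_l)$ are forward $T$-orbits in $\mathbb H^2$. Their initial points do not depend on $n$, so Lemma 3 applies to both. For $0\le j\le n$,
$$d_{2j}=U_j+U'_{n-j},\qquad d_{2j+1}=Y_j-\overline{Y'_{n-j-1}},$$
where $Y'_{-1}=w_{2n+1}$ is fixed.

Treating $j\le n/\log n$ and $j>n/\log n$ separately, we find $Y_j=ij\sigma_n+o(n\sigma_n)$ uniformly for $j\le n$, and likewise for $Y'_j$. Hence $d_{2j+1}\sim in\sigma_n$ uniformly for $0\le j\le n$. We now evaluate the three parts of (3).

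*Boundary terms.* Since $d_0\sim d_{2n}\sim i\sigma_n$,
$$\frac1{d_0\bar d_1}-\frac1{d_{2n}d_{2n+1}}\sim\frac2{n\sigma_n^2}.$$

*Even $k$.* Here $\varphi_k[z,w]=1$, so these terms contribute
$$-\sum_{j=1}^n\frac1{d_{2j-1}d_{2j+1}}\sim\frac1{n\sigma_n^2}.$$

*Odd $k$.* These terms contribute $-\sum Q_{j,l}$, summed over $j,l\ge0$ with $j+l=n-1$, where
$$Q_{j,l}=\frac{f[Y_j,Y'_l]}{(U_j+U'_{l+1})(U_{j+1}+U'_l)},\qquad f[z,w]=\sum_\nu\frac{a_\nu}{(z-b_\nu)(w-b_\nu)}.$$
Consider the terms with $j\le l$. For fixed $j$ we have $Q_{j,l}=O(n^{-1}\sigma_n^{-3})$, which is negligible. Given $\epsilon>0$, Lemma 3 provides $J\ge2$ such that, for all large $n$ and $J\le j\le l$, the term $Q_{j,l}$ equals
$$\frac1{l\sigma_n}\cdot\frac{M}{j\sigma_j(\sigma_j+\sigma_n)^2}$$
up to a relative error of modulus at most $\epsilon$.

Since $1/l-1/n=O(j/n^2)$, replacing $1/l$ by $1/n$ changes the sum of these expressions by $O(n^{-1}\sigma_n^{-4})$. The second factor is decreasing in $j$, and $d\sigma_t/dt=M/(t\sigma_t)$. Therefore
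$$\sum_{J\le j\le (n-1)/2}\frac{M}{j\sigma_j(\sigma_j+\sigma_n)^2}=\int_{\sigma_J}^{\sigma_{n/2}}\frac{d\sigma}{(\sigma+\sigma_n)^2}+O(\sigma_n^{-2})\sim\frac1{2\sigma_n}.$$
Thus $\sum_{j\le l}Q_{j,l}\sim1/(2n\sigma_n^2)$. Exchanging the two orbits gives the same result for $j>l$. The contribution of odd $k$ is therefore asymptotic to $-1/(n\sigma_n^2)$.

In total, the right side of (3) is asymptotic to $(2+1-1)/(n\sigma_n^2)=1/(Mn\log n)$.

Let $\lambda_n$ be $2\pi^2Mn\log n$ times the image of $\mu$ under $p\mapsto(p,T^np)\in\mathbb R^4$. For $\zeta\in\mathbb H^4$, let $\mathbf P_\zeta$ be the tensor product of the four Poisson kernels. We have proved
$$\int\mathbf P_\zeta\,d\lambda_n\to1=\int\mathbf P_\zeta\,d(\mu\times\mu)\qquad\text{for every }\zeta\in\mathbb H^4.$$

Put $\mathbf P_*=\mathbf P_{(i,i,i,i)}$. Under the Cayley transform, the functions $P_z/P_i$ become the Poisson kernels of the disc. These span a dense space of continuous functions on the circle. So the functions $\mathbf P_\zeta/\mathbf P_*$ span a dense subspace of $C((\mathbb R\cup\{\infty\})^4)$.

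The measures $\mathbf P_*\lambda_n$ have bounded mass, and hence converge weakly to $\mathbf P_*\cdot(\mu\times\mu)$. Test this convergence against $(g\otimes h)/\mathbf P_*$, which is bounded and continuous almost everywhere. This proves Theorem B. $\square$

## 4. Itineraries and distortion

Let $\mathcal A$ be the set of components of $\mathbb R\setminus\{b_1,\dots,b_r\}$. Let $\omega_n\in\mathcal A$ be the component containing $y_n$. Since $f'=\sum_\nu a_\nu(y-b_\nu)^{-2}$, we have
$$f'>0,\qquad |f''|\le\kappa\,(f')^{3/2},\qquad \kappa=2(\min_\nu a_\nu)^{-1/2}.\tag{7}$$
This is the self-concordance inequality for logarithmic barriers [NN]. It gives a distortion bound that is uniform over all words.

**Lemma 4.** *Let $W=I_1\cdots I_n$ be a word in $\mathcal A$, and let $(s,t)\in\mathbb R^2$. There is a unique solution of (1) at times $1,\dots,n$ with*
$$y_0=s,\qquad y_{n+1}=t,\qquad y_k\in I_k\quad(1\le k\le n),$$
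*and it depends smoothly on $(s,t)$. Let $A$ be the $n\times n$ tridiagonal matrix with diagonal entries $2+f'(y_k)$ and adjacent entries $-1$. Put $D_W(s,t)=\det A$. Then:*

1. *$\partial_ty_1=1/D_W>0$;*
2. *$\partial_sy_1=(A^{-1})_{11}$ and $\partial_ty_n=(A^{-1})_{nn}$ lie in $(0,1)$;*
3. *$|\partial_s\log D_W|\le\kappa$ and $|\partial_t\log D_W|\le\kappa$.*

*Proof.* The solutions are the critical points in $I_1\times\dots\times I_n$ of
$$\frac12\sum_{k=0}^n(y_{k+1}-y_k)^2-\sum_{k=1}^n\sum_\nu a_\nu\log|y_k-b_\nu|.$$
This function tends to $+\infty$ at the boundary and at infinity, and its Hessian $A$ is positive definite. So it has a unique critical point. Smoothness follows from the implicit function theorem.

Put $V_k=f'(y_k)$, $\delta_k=\partial_ty_k$ and $\varepsilon_k=\partial_sy_k$. The vectors $(\varepsilon_k)_{k=1}^n$ and $(\delta_k)_{k=1}^n$ are the first and last columns of $A^{-1}$. Cramer's rule gives $\delta_1=1/D_W$.

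Let $p_k=\delta_{k+1}-\delta_k$. Then $p_0=\delta_1>0$ and
$$p_k-p_{k-1}=V_k\delta_k.$$
By induction, $p_k$ is positive and increasing. So $\delta_k$ increases strictly from $\delta_0=0$ to $\delta_{n+1}=1$. Symmetrically, $\varepsilon_k$ decreases strictly from $1$ to $0$. This proves the first two statements.

The $k$-th column of $A^{-1}$ is proportional to $\delta$ on the indices $\le k$ and to $\varepsilon$ on the indices $\ge k$. Its equation at index $k$ gives
$$\frac1{(A^{-1})_{kk}}=2+V_k-\frac{\delta_{k-1}}{\delta_k}-\frac{\varepsilon_{k+1}}{\varepsilon_k}=\frac{\delta_{k+1}}{\delta_k}-\frac{\varepsilon_{k+1}}{\varepsilon_k}\ge\frac{p_k}{\delta_k}.$$
Using (7), we obtain
$$\begin{aligned}|\partial_t\log D_W|&=\Big|\sum_{k=1}^n(A^{-1})_{kk}f''(y_k)\delta_k\Big|\le\kappa\sum_{k=1}^n\frac{\delta_k^{1/2}(p_k-p_{k-1})^{3/2}}{p_k}\\&\le\kappa\sqrt{\delta_n}\sum_{k=1}^n\frac{p_k-p_{k-1}}{\sqrt{p_k}}\le2\kappa\sqrt{\delta_np_n}\le\kappa,\end{aligned}$$
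because $\delta_n+p_n=1$. The bound for $\partial_s$ is symmetric. $\square$

Since $\mu=dy_0\,dy_1$, Lemma 4 gives
$$\mu\{\omega_1\cdots\omega_n=W\}=\iint_{\mathbb R^2}\frac{ds\,dt}{D_W(s,t)}\in(0,\infty].\tag{8}$$

**Lemma 5.** *Let $\Gamma\subset\mathcal A^{\mathbb N}$ be a Borel set with $\mu\{(\omega_1,\omega_2,\dots)\in\Gamma\}>0$. Then for every $I\in\mathcal A$,*
$$\mu\{\omega_0=I,\ (\omega_1,\omega_2,\dots)\in\Gamma\}>0.$$

*Proof.* By Lemma 4, only countably many values of $y_1$ on the line $y_0=s$ lead to a pole at a positive time. Let $\rho_{s,L}$ be the image of length measure on $\{y_0=s,\ |y_1|\le L\}$ under $(\omega_1,\omega_2,\dots)$. For the cylinder $[W]$ of any word, Lemma 4 gives
$$\rho_{s,L}[W]=\int\frac{\mathbf 1\{|y_1(s,t)|\le L\}}{D_W(s,t)}\,dt\le e^{\kappa|s-s'|}\rho_{s',\,L+|s-s'|}[W].$$
This inequality between finite measures extends to all Borel sets.

By Fubini's theorem, $\rho_{s,L}(\Gamma)>0$ for some $s$ and $L$. So the event has positive length on every line $y_0=s'$. Integrate over $s'\in I$. $\square$

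Let $I_-=(-\infty,b_1)$ and $I_+=(b_r,\infty)$. Define
$$W_*=I_+I_-I_+I_-I_+,\qquad B=\{\omega_{-2}\cdots\omega_2=W_*\}.$$
Define the past and future σ-algebras
$$\mathcal P=\sigma(\omega_k:k\le2),\qquad\mathcal F=\sigma(\omega_k:k\ge-2).$$

**Lemma 6.** *The set $B$ is bounded, has positive measure, and has null boundary. Let $m=\mu(\,\cdot\cap B)/\mu(B)$. There is $C\ge1$ such that*
$$C^{-1}m(E)m(F)\le m(E\cap F)\le C\,m(E)m(F)\qquad(E\in\mathcal P,\ F\in\mathcal F).\tag{9}$$
*More precisely, the joint law under $m$ of $(\omega_k)_{k<0}$ and $(\omega_k)_{k>0}$ has a density between $C^{-1}$ and $C$ with respect to the product of its marginals.*

*Proof.* The function $\psi(y)=2y+f(y)$ is an increasing bijection from each of $I_\pm$ onto $\mathbb R$. On $B$,
$$\psi(y_0)=y_{-1}+y_1<2b_1,\qquad\psi(y_{\pm1})=y_0+y_{\pm2}>2b_r.$$
So $y_0$ and $y_{\pm1}$ are bounded, and hence $B$ is bounded. It follows that $\psi(y_0)$ is bounded, so $y_0$ lies in a fixed compact set $K\subset I_+$. The measure of $B$ is positive by (8). Its boundary lies in finitely many algebraic curves.

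Consider a word $W=W^-I_+W^+$, with the displayed letter at time $0$, whose cylinder lies in $B$. For the solution in Lemma 4 with outer boundary values $(s,t)$, the Schur complement formula gives
$$D_W(s,t)=D_{W^-}(s,y_0)\,D_{W^+}(y_0,t)\,\big(2+f'(y_0)-\theta_--\theta_+\big).$$
Here $\theta_\pm$ are diagonal corner entries of the inverse matrices for $W^\pm$. They lie in $(0,1)$ by Lemma 4. Since $y_0\in K$, the last factor lies between two positive constants.

By the third statement of Lemma 4, replacing $y_0$ by $0$ in the other two factors changes them by bounded ratios. So (8) shows that the measure of the cylinder is comparable to
$$\int\frac{ds}{D_{W^-}(s,0)}\cdot\int\frac{dt}{D_{W^+}(0,t)},$$
with constants independent of $W$.

Fix the lengths of $W^\pm$. Sum this comparison over $W^-$, over $W^+$, and over both. Since $0<\mu(B)<\infty$, we obtain (9) for past and future cylinders, with a uniform constant. The monotone class theorem gives the statement about densities, and hence (9) in general. $\square$

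## 5. Proof of Theorem A

**Step 1: almost every orbit visits $B$ infinitely often.** We use a last-visit argument, as for Markov fibred systems [ADU]. Let
$$E=B\setminus\bigcup_{n\ge1}T^{-n}B\in\mathcal F.$$
The sets $B\cap T^{-n}E$, $n\ge0$, are disjoint, and $T^nB\in\mathcal P$. By (9),
$$1\ge\sum_{n\ge0}m(T^{-n}E)=\sum_{n\ge0}m(T^nB\cap E)\ge C^{-1}m(E)\sum_{n\ge0}m(T^nB).$$
By Theorem B,
$$m(T^nB)=m(T^{-n}B)\sim\frac{\mu(B)}{2\pi^2M\,n\log n}.\tag{10}$$
The last series therefore diverges, and $m(E)=0$. So the points whose orbit has a last visit to $B$ form a null set.

Suppose that, on a set of positive measure, $W_*$ occurs only finitely often in $(\omega_1,\omega_2,\dots)$. Apply Lemma 5 five times to prefix $W_*$. This produces a set of positive measure of orbits with a last visit to $B$, a contradiction. So almost every orbit visits $B$ infinitely often in the future.

The first return map $T_B$ is thus defined almost everywhere on $B$. It is injective and piecewise a power of $T$, so it is an automorphism of the probability space $(B,m)$. Consequently, almost every orbit also visits $B$ infinitely often in the past.

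A wandering set of positive measure for $T$ would give one for $T_B$, contrary to Poincaré recurrence. Hence $T$ is conservative.

**Step 2: itineraries generate.** Take two orbits with the same itinerary, in which $W_*$ occurs infinitely often in both directions. By (1) and the mean value theorem, the differences $\Delta_n=y_n-y'_n$ satisfy
$$\Delta_{n+1}+\Delta_{n-1}=(2+c_n)\Delta_n,\qquad c_n>0.$$
Hence
$$|\Delta_{n+1}|+|\Delta_{n-1}|\ge(2+c_n)|\Delta_n|,$$
and $|\Delta_n|$ is convex in $n$. It is bounded along the visits to $B$, which tend to both $+\infty$ and $-\infty$. So it is constant, and the inequality forces it to be zero.

The itinerary map is therefore injective on a conull Borel set. By the Lusin–Souslin theorem, the $\omega_n$ generate the Borel σ-algebra modulo null sets.

**Step 3: ergodicity.** Let $g$ be a function on $B$ depending on finitely many $\omega_k$. Its forward Birkhoff limit under $T_B$ is $\mathcal F$-measurable, and its backward limit is $\mathcal P$-measurable. Both equal the conditional expectation of $g$ on the $T_B$-invariant σ-algebra.

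By Step 2, such functions $g$ are dense in $L^1(m)$. So every $T_B$-invariant set $E$ belongs, modulo null sets, to both $\mathcal P$ and $\mathcal F$. Applying (9) to $E$ and $B\setminus E$ gives $m(E)\,m(B\setminus E)=0$. Thus $T_B$ is ergodic.

Since almost every orbit meets $B$, the map $T$ is ergodic. By conservativity and ergodicity, almost every forward orbit meets every member of a countable base of open sets, and so is dense.

**Step 4: the K-property.** Clearly $T^{-1}\mathcal F\subset\mathcal F$. The sets $T^{-n}B\in\mathcal F$, $n\ge0$, have finite measure and cover almost everything. In view of Step 2, it remains to show that $\mathcal T=\bigcap_nT^{-n}\mathcal F$ is trivial. Note that $T\mathcal T=\mathcal T$. The argument follows the exactness criterion of Miernowski and Nogueira [MN].

Call $Z$ an *$n$-loop* if it is a cylinder prescribing $\omega_{-2},\dots,\omega_{n+2}$ and is contained in $B\cap T^{-n}B$. Then $T^nZ\in\mathcal P$ and $T^nZ\subset B$. For $E\in\mathcal T$, applying (9) to $T^nZ$ and $B\setminus T^nE$ gives
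$$m(B\setminus T^nE)\le C\,\frac{m(Z\setminus E)}{m(Z)}.\tag{11}$$

We claim that $\mu(E\cap TE)>0$ whenever $E\in\mathcal T$ and $\mu(E)>0$. After replacing $E$ by an iterate, we may assume $m(E)>0$. Apply the martingale convergence theorem along the return times of a typical point of $E\cap B$. It provides loops $Z$ for which $m(Z\setminus E)/m(Z)$ is arbitrarily small. By (11), for any $\epsilon>0$ some iterate $E'$ of $E$ satisfies $m(B\setminus E')<\epsilon$.

Fix a $5$-loop and a $6$-loop, given by the words $W_*W_*$ and $W_*I_+W_*$. Both have positive measure by (8). Applying (11) to $E'$ and these two loops, we find for small $\epsilon$ that $m(T^5E')>1/2$ and $m(T^6E')>1/2$. This proves the claim.

For any $E\in\mathcal T$, the set $E\setminus TE\in\mathcal T$ is disjoint from its image, so it is null by the claim. The same holds with the complement of $E$ in place of $E$. Hence $E$ is invariant, and it is trivial by Step 3. $\square$

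## 6. Proof of Theorem C

This is a law of Darling–Kac type [DK], which we derive directly from (9) and (10). Put
$$S_N=\sum_{n=1}^N\mathbf 1_B\circ T^n,\qquad S_N^-=\sum_{n=1}^N\mathbf 1_B\circ T^{-n},\qquad A_N=\int S_N\,dm.$$
By (10),
$$A_N\sim\frac{\mu(B)\log\log N}{2\pi^2M},\qquad m(S_{2N}\ne S_N)\le A_{2N}-A_N\to0.\tag{12}$$

Let $\tau_j$ be the $j$-th return time to $B$, with $\tau_0=0$. For integers $j,l\ge0$, the preimage of $\{S_N^-\ge j,\ S_N\ge l\}$ under $T_B^j$ is $\{\tau_j\le N,\ \tau_{j+l}-\tau_j\le N\}$. Hence $S_N^-$ and $S_N$ have the same law under $m$, and
$$m(S_N\ge j+l)\le m(S_N^-\ge j,\ S_N\ge l)\le m(S_{2N}\ge j+l).\tag{13}$$
By (9), (13) and Markov's inequality, $m(S_N\ge2j)\le C(A_N/j)^2$. So $S_N/A_N$ is uniformly integrable for large $N$.

Pass to any subsequence along which $S_N/A_N$ converges in law. Let $G(t)$ be the probability that the limit exceeds $t$. Uniform integrability gives $\int_0^\infty G=1$.

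Let $s,t>0$ be such that $G$ is continuous at $s$, $t$ and $s+t$. Put
$$\chi_N^-=\mathbf 1\{S_N^-\ge sA_N\},\qquad\chi_N^+=\mathbf 1\{S_N\ge tA_N\}.$$
Since $|S_N\circ T_B-S_N|\le\tau_1$ and $A_N\to\infty$, we have $\chi^+_N\circ T_B-\chi^+_N\to0$ in $L^2(m)$. Every weak limit point of $\chi^+_N$ is therefore $T_B$-invariant, and hence constant. So $\chi^+_N\to G(t)$ weakly. Likewise $\chi^-_N\to G(s)$ weakly.

On $B$, the function $\chi_N^-$ depends only on $(\omega_k)_{k<0}$, and $\chi_N^+$ depends only on $(\omega_k)_{k>0}$. Their tensor product converges weakly to $G(s)G(t)$ in $L^2$ of the product of the two marginals. Testing against the bounded density from Lemma 6 gives
$$\int\chi_N^-\chi_N^+\,dm\to G(s)G(t).$$
By (12) and (13), the same integral tends to $G(s+t)$.

By right continuity, $G(s+t)=G(s)G(t)$ for all $s,t>0$. Since $G$ is monotone and has integral one, $G(t)=e^{-t}$. Thus $S_N/A_N\to\mathcal E$ in law along the full sequence.

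The weak convergence of the bounded functions $\chi_N^+$ gives the same limit under every probability measure absolutely continuous with respect to $m$. For a probability measure absolutely continuous with respect to $\mu$, move each point to its first visit to $B$. The resulting law is absolutely continuous with respect to $m$. The sum $S_N$ changes by at most the hitting time, which is finite almost everywhere and independent of $N$. So the limit is again $\mathcal E$.

Finally, $T$ is conservative and ergodic, so Hopf's ratio ergodic theorem [A2] gives
$$\frac1{S_N}\sum_{n=1}^Ng\circ T^n\to\frac1{\mu(B)}\int g\,d\mu\qquad\text{almost everywhere}.$$
Together with (12), this proves Theorem C. $\square$
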